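# Generic uniqueness for the Calderón problem with data on disjoint sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension $n\ge3$, we prove that a generic smooth potential is determined by Dirichlet data supported in an arbitrary open subset of the boundary and Neumann data measured on another one. Uniqueness holds among all bounded potentials which coincide with it near one point of these sets. For interior sources and receivers, this last condition is not needed.

## 1. Introduction

This article shows that, for a generic potential, the inverse problem for the Schrödinger equation requires no geometric relation between the set where solutions are generated and the set where they are observed.

Let $\Omega\subset\mathbf R^n$, $n\ge3$, be a bounded connected open set with smooth boundary. All potentials are real. We call $q\in L^\infty(\Omega)$ *admissible* if $0$ is not a Dirichlet eigenvalue of $-\Delta+q$. The Dirichlet-to-Neumann map is then $\Lambda_q\varphi=\partial_\nu u|_{\partial\Omega}$, where $(-\Delta+q)u=0$ and $u|_{\partial\Omega}=\varphi$. Given nonempty open sets $B,F\subset\partial\Omega$, the partial data problem asks whether
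$$\Lambda_{q_1}\varphi|_F=\Lambda_{q_2}\varphi|_F\quad\text{for all }\varphi\in C_c^\infty(B)\tag{1.1}$$
implies $q_1=q_2$. The case of full data is due to Sylvester and Uhlmann [SU]. The work of Bukhgeim and Uhlmann [BU] led to the following result.

**Theorem 1.1** (Kenig, Sjöstrand and Uhlmann [KSU]). *Let $y_0$ lie outside the convex hull of $\overline\Omega$. If $B$ and $F$ are neighbourhoods of the faces $\{(x-y_0)\cdot\nu\ge0\}$ and $\{(x-y_0)\cdot\nu\le0\}$, then (1.1) implies $q_1=q_2$.*

Caro, Dos Santos Ferreira and Ruiz [CDR1, CDR2] obtained the corresponding stability estimates, starting from a quantitative form of Helgason's support theorem. For $B=F$, the geometric restrictions were recently removed.

**Theorem 1.2** (OpenAI [OA]). *A smooth positive conductivity is determined by its Dirichlet-to-Neumann map on any nonempty open set $B=F$.*

The same preprint treats Riemannian metrics. Chen, Jiang, Liu and Tao [CJLT] recover smooth potentials on manifolds from full data.

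In these results $B$ and $F$ overlap. The problem for arbitrary disjoint sets was posed by Kenig and Salo [KS2], who noted that even its linearization was open. Uniqueness is known for certain interlaced arcs in the plane [IUY], and for certain pairs of faces which cover the boundary up to a null set [KS1]. Daudé, Kamran and Nicoleau [DKN1, DKN2] showed that it can fail.

Here is a Euclidean example of their type. Take $\Omega=\{1<|x|<e\}$, let $B$ and $F$ be the two boundary spheres, and set
$$q_1=|x|^{-2}Q(\log|x|),\qquad q_2=|x|^{-2}Q(1-\log|x|),\qquad 0\le Q\in C_c^\infty(0,1).$$
Separation of variables gives (1.1), although $q_1\ne q_2$ in general. Note that the potentials agree near $B\cup F$, and that the support of their difference separates $B$ from $F$.

We prove that such examples are exceptional, in every domain and for every choice of $B$ and $F$.

**Theorem 1.3.** *There is a dense $G_\delta$ set $\mathcal G\subset C^\infty(\overline\Omega)$ of admissible potentials with the following property. Let $q_1\in\mathcal G$, let $q_2\in L^\infty(\Omega)$ be admissible, and let $B,F\subset\partial\Omega$ be any nonempty open sets. If (1.1) holds and $q_1=q_2$ near one point of $B\cup F$, then $q_1=q_2$ in $\Omega$.*

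**Theorem 1.4.** *The set $\mathcal G$ can be chosen so that the following also holds. Let $q_1\in\mathcal G$, let $q_2$ be admissible, and let $B,F\subset\Omega$ be any nonempty open sets. If the two Dirichlet Green functions agree on $F\times B$, then $q_1=q_2$ in $\Omega$.*

The potential $q_2$ need not be generic, smooth or close to $q_1$. The example shows that genericity cannot be omitted. We do not know whether the condition near one point can be omitted from Theorem 1.3.

The mechanism is the following. At a point where the two potentials begin to differ, equality of the data forces an approximate reflection law for the solutions of the *first* equation. Analytic potentials can obey such a law. We show that an arbitrarily small bump on one side of the mirror, with none on the other side, destroys it. A fine lattice of bumps without mirror symmetry destroys all such laws at once. Baire's theorem then gives $\mathcal G$.

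Several ingredients have precedents. Mixed Green functions and the use of shrinking spheres come from [OA], see also [CJLT]. Section 4 is a Euclidean version of that scheme, proved in full because the statements of [OA] do not cover our situation. The spectral decomposition in Section 2 is the common basis method [Ze]. The category argument is in the spirit of the construction of CR structures without solutions [Ni]. The main new points are the localization of singularities in Proposition 2.2 and their removal in Section 3.

Section 2 constructs the mixed Green function, and Section 3 studies the effect of a bump. Section 4 treats singularities close to the diagonal. The theorems are proved in Section 5.

## 2. Continuation of the mixed Green function

We write $x=(x_1,x')$ and $x^*=(-x_1,x')$. Balls are denoted by $\mathbb B(a,r)$, and $\mathbb B_r=\mathbb B(0,r)$. In Sections 2 and 3 only exponents need to be uniform. The constants hidden in $\lesssim$ may depend on the potentials, the scale and all other fixed data.

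### 2.1. Carleman weights

Let $P,P'$ be Schrödinger operators with bounded potentials. A function $K(x,y)\in L^2_{\rm loc}$ *solves the pair* $(P,P')$ if $P_xK=P'_yK=0$. It then solves the elliptic equation $(P_x+P'_y)K=0$, so it is $C^1$ and has the unique continuation property. Moreover $\partial_x^\alpha\partial_y^\beta K\in L^2_{\rm loc}$ for $|\alpha|,|\beta|\le2$.

A smooth function $\psi$ on the closure of a bounded open set $O$ is a *Carleman weight* if $\nabla\psi\ne0$ and its Hessian has positive trace on every 2-plane containing $\nabla\psi$. By [Hö, Theorem 8.3.1], for large $\tau$,
$$\tau^{3/2}\|e^{\tau\psi}w\|_{L^2}\lesssim\|e^{\tau\psi}Pw\|_{L^2},\qquad w\in H^2_0(O).\tag{2.1}$$
The condition is open and conformally invariant. The traces vanish for $\psi=\log|x|$ and for $\psi=\omega\cdot x/|x|^2$. In these cases $h\circ\psi$ is a Carleman weight whenever $h'\neq0$ and $h''>0$.

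The weights $\pm\log|x-a|+\kappa\log^2|x-a|$, with $\kappa$ small, give the three spheres inequality. Suppose that $Pw=0$ and $\|w\|_{L^2}\le1$ in $\{r_0<|x-a|<r_1\}$, and that $\|w\|_{L^2}\le\sigma\le1$ in a collar of one boundary sphere. If $r_*$ is the radius of the other one, then
$$\|w\|_{H^1(\text{a shell around }|x-a|=r)}\lesssim\sigma^\theta\qquad\text{for every }\theta<\frac{|\log(r_*/r)|}{\log(r_1/r_0)}.\tag{2.2}$$

**Lemma 2.1.** *Let $\psi_j$ be Carleman weights on $O_j$. Put $O=O_1\times O_2$ and $\Phi=\psi_1(x)+\psi_2(y)$. Let $S$ be closed in $O$, with $S\cap\{\Phi\ge0\}$ compact, and let $K$ solve $(P,P')$ in $O\setminus S$. For every positive $m>\sup_S\Phi$, there is a solution in $O\cap\{\Phi>0\}$ which equals $K$ where $\Phi>m$.*

*Proof.* Choose $\chi\in C^\infty(O)$ vanishing near $S$, such that $\Phi<m$ on $\operatorname{supp}(1-\chi)$ and $\operatorname{supp}(1-\chi)\cap\{\Phi\ge0\}$ is compact. Let $\vartheta\in C_c^\infty(O)$ equal $1$ near this compact set. Put
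$$g_1=\vartheta P_x(\chi K),\qquad g_2=\vartheta P'_y(\chi K),\qquad e=P'_yg_1-P_xg_2 .$$
Then $e\in L^2$ is supported in $\{\Phi\le0\}$. Hence $\|e\|_\tau\lesssim1$, where $\|\cdot\|_\tau=\|e^{\tau\Phi}\cdot\|_{L^2}$.

In $L^2(O_1,e^{2\tau\psi_1}dx)$, let $R_1$ be the orthogonal projection onto $PH_0^2(O_1)$ followed by the inverse of $P$. By (2.1), $R_1$ and $PR_1$ have norm at most $1$ for large $\tau$. Define $R_2$ in the same way in the variable $y$. Operators in different variables commute, so $w_\tau=R_1g_1$ satisfies
$$P'_yw_\tau=g_2+R_1e .$$
Applying $R_2$ gives $w_\tau=R_2g_2+R_1R_2e$, whence
$$P_xw_\tau=g_1-R_2e+PR_1R_2e .$$
Both errors are bounded in $\|\cdot\|_\tau$. Thus (2.1) gives $\|w_{\tau+1}-w_\tau\|_\tau\lesssim1$. Along the integers, $w_\tau$ therefore converges in $L^2_{\rm loc}(\{\Phi>0\})$ to a solution $w$ of $P_xw=g_1$, $P'_yw=g_2$. Since $\|w_\tau\|_\tau\lesssim e^{m\tau}$, the limit vanishes where $\Phi>m$. The required function is $\chi K-w$. ∎

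### 2.2. Location of the singularities

Fix a nonempty open set $B\subset\partial\Omega$, and let $H$ be the closure of $C_c^\infty(B)$ in $H^{1/2}(\partial\Omega)$. Write $P_j=-\Delta+q_j$. For admissible $q_j$, let $G_j$ be the Dirichlet Green function, and let $u_j^\varphi$ be the solution with boundary value $\varphi\in H$. By the Runge theorem of Lax and Malgrange, the $u_j^\varphi$ approximate every solution defined near a compact convex subset of $\Omega$.

In this subsection only, $\varphi\mapsto u_1^\varphi$ may be any bounded linear map from $H$ into the $L^2$ solutions of $P_1u=0$ in an open set $\Omega_1\subset\Omega$.

Let $X\subset\Omega_1$ be open and $A\subset\Omega$ compact and convex. We say that the *mixed Green function* $K_1$ exists on $X\times(\Omega\setminus A)$ if there is a solution $K_1$ of $(P_1,P_2)$ in this set, of class $H^2$ in $y$ up to $\partial\Omega$, such that
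$$K_1|_{y\in\partial\Omega}=0,\qquad \int_B\varphi(y)\,\partial_{\nu_y}K_1(x,y)\,dS(y)=-u_1^\varphi(x).\tag{2.3}$$
The complement in $\Omega$ of the union of two compact convex sets is connected. By unique continuation, all these functions are therefore restrictions of a single function $K_1$. If $\chi\in C_c^\infty(\Omega)$ equals $1$ near $A$, Green's formula gives
$$u_1^\varphi(x)=\int K_1(x,y)\,P_2(\chi u_2^\varphi)(y)\,dy,\qquad x\in X.\tag{2.4}$$

Conversely, suppose that $\|u_1^\varphi\|_{L^2(X)}\lesssim\|u_2^\varphi\|_{L^2(A)}$. Then $u_2^\varphi|_A\mapsto u_1^\varphi|_X$ extends to a bounded operator from $L^2(A)$ into the solutions in $X$. Applying it to $G_2(\cdot,y)$ shows that $K_1$ exists on $X\times(\Omega\setminus A)$.

Define
$$I_x=\{y:\ y'=x',\ y_1\le x_1,\ |y_1|\le|x_1|\}.$$
This is the segment $[x^*,x]$ if $x_1\ge0$, and the point $x$ otherwise.

**Proposition 2.2.** *Given $M,R,L,\varepsilon>0$, there is $\eta_0>0$, depending only on these numbers and on $\Omega,B$, with the following property. Suppose that $|q_j|\le M$ and $\mathbb B(p,3R)\subset\Omega_1$. Let $U$ be a half-space or a ball of radius $R$, with $p\in\partial U$, and assume that $u_1^\varphi=u_2^\varphi$ in $U\cap\mathbb B(p,3R)$ for all $\varphi$. Use coordinates with origin $p$, with $e_1$ the outer normal of $U$ at $p$, and with unit of length $\eta<\eta_0$. Then $K_1$ exists at all $(x,y)$ such that $|x|\le L$ and $\operatorname{dist}(y,I_x)>\varepsilon$.*

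*Proof.* The affine function $a\mapsto|y-a|^2-|x-a|^2$ is nonpositive on $\{a_1<0\}$ exactly when $y\in I_x$. So if $y\notin I_x$, some ball with centre in $\{a_1<0\}$ contains $x$ and excludes $y$. One such ball serves for all large $y$. By compactness, it suffices to fix $a$ with $a_1<0$ and radii $r_0<r_1<r_2<r_3$ with $r_0<|a_1|$, and to prove that for small $\eta$
$$\|u_1^\varphi\|_{L^2(\mathbb B(a,r_1))}\lesssim\|u_2^\varphi\|_{L^2(\mathbb B(a,r_3))}.\tag{2.5}$$
For small $\eta$ we have $\mathbb B(a,r_0)\subset U$. Put $R'=R/\eta$ and $T=\log(R'/r_0)$.

*Step 1.* Let $w=G_2g$, where $g$ is supported in $\mathbb B(a,r_0)$ and $\|g\|_{L^2}\le1$. Suppose that $\|\partial_\nu w\|_{H'}\le\sigma\le1$. Let $N_1$ be the $L^2$ norm of $w$ on $\{3R'/4<|y-a|<R'\}$, and $N_2$ its $H^1$ norm on $\Omega\setminus\mathbb B(a,R'/2)$.

Hölder stability in the interior for the Cauchy problem [ARRV] gives $N_1\lesssim\sigma^\alpha N_2^{1-\alpha}$, with $\alpha>0$ depending only on $\Omega,B,R,M$. By a cutoff and the invertibility of $P_2$, $N_2$ is controlled by the norm of $w$ on $\{R'/4<|y-a|<R'/2\}$. So (2.2) gives $N_2\lesssim N_1^{1-2/T}$. It follows that $N_1\lesssim\sigma^\gamma$, where $\gamma=\alpha/(\alpha+2/T)$. A second use of (2.2) yields
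$$\|w\|_{H^1(\text{a shell around }|y-a|=r_2)}\lesssim\sigma^{\theta_2}\qquad\text{if }\theta_2<\gamma\log(r_2/r_0)/T.\tag{2.6}$$
Since $\gamma\to1$ as $\eta\to0$, for small $\eta$ we can also fix $\theta_1$ with $\log(r_1/r_0)/T<\theta_1<\theta_2$.

*Step 2.* Let $\mathcal A\varphi=u_2^\varphi|_{\mathbb B(a,r_0)}$. Write $\varphi=\varphi_\infty+\sum_{k\ge k_0}\varphi_k$, where $\mathcal A\varphi_\infty=0$ and $\varphi_k$ is the spectral projection for $(\mathcal A^*\mathcal A)^{1/2}$ on $(e^{-k-1},e^{-k}]$. Recall that $u_1^\varphi=u_2^\varphi$ on $\mathbb B(a,r_0)$. Unique continuation and (2.2) give $u_1^{\varphi_\infty}=0$ on $\mathbb B(a,R')$, and
$$\|u_1^{\varphi_k}\|_{L^2(\mathbb B(a,r_1))}\lesssim e^{-k(1-\theta_1)}\|\varphi_k\|.$$
We have $\varphi_k=\mathcal A^*g$ with $\|g\|\le e^{k+1}\|\varphi_k\|$. The function $w=G_2g$ has Neumann data of norm comparable to $\|\varphi_k\|$ in $H'$. Take $\chi$ equal to $1$ inside the shell in (2.6) and to $0$ outside it. Then
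$$\|\varphi_k\|^2=\int g\,u_2^\varphi=\int w\,P_2(\chi u_2^\varphi)\lesssim e^{k(1-\theta_2)}\|\varphi_k\|\,\|u_2^\varphi\|_{L^2(\mathbb B(a,r_3))}.$$
Since $\sum_k e^{-k(\theta_2-\theta_1)}$ converges, (2.5) follows. ∎

### 2.3. Polynomial potentials at small scales

Consider right cylinders $Q\subset\mathbb B_{20}$, in any position, with convex cross-section. Let $Q_0$ be the middle cross-section of $Q$, and $Q^\varepsilon$ the $\varepsilon$-neighbourhood of $Q$.

We call a real polynomial $b$ *$\varepsilon$-flat* if $|b|\le1$ on $\mathbb B_{21}$ and the following holds for every such $Q$. Each solution $u$ of $(-\Delta+b)u=0$ in $Q^\varepsilon$ has the same Cauchy data on $Q_0$ as a harmonic function in $Q$, whose $C^1$ norm is $\lesssim\|u\|_{L^2(Q^\varepsilon)}$. The same must hold with $-\Delta+b$ and $-\Delta$ exchanged. The new function is unique, so these operations are linear and agree on overlapping cylinders with the same middle hyperplane.

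**Corollary 2.3.** *Let $q_0$ be a real polynomial and $\varepsilon>0$. If $\eta$ is small enough, then $\eta^2q_0(p+\eta\,\Theta x)$ is $\varepsilon$-flat for every $p\in\overline\Omega$ and every orthogonal matrix $\Theta$.*

*Proof.* Take the middle hyperplane to be $\{x_1=0\}$. After a dilation independent of $\eta$ and of the cylinder, we may assume that $|q_0|\le1$ on the complex ball of radius $2$. We apply Section 2.2 in the unit ball, with $q_2=q_0$ and with $B$ the whole sphere.

By analytic regularity and the Cauchy–Kovalevskaya theorem, $u_2^\varphi$ has the same Cauchy data on $\{x_1=0\}$ as a harmonic function in a fixed ball $\mathbb B_{3R}$. This function depends boundedly on $\varphi$. Let $u_1^\varphi$ equal it for $x_1>0$, and equal $u_2^\varphi$ for $x_1<0$. Then $u_1^\varphi$ solves the equation with potential $q_1=q_0\mathbf 1_{x_1<0}$.

Proposition 2.2 and (2.4) give the required bound on one half of $Q$ when $u=u_2^\varphi$. The other half is symmetric, and Runge approximation gives the general case. For the converse operation, take $q_2=0$ and $q_1=q_0\mathbf 1_{x_1>0}$. ∎

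## 3. Removing singularities with a bump

A *$\delta$-bump* is a function $0\le V\in C_c^\infty(\mathbb B_\delta)$ which is positive on $\overline{\mathbb B}_{\delta/2}$. Its size will play no role. In this section, $c$ and $C$ depend only on $n$ unless stated otherwise.

### 3.1. Holomorphic families of exponential solutions

Let $\mathcal N=\{\zeta\in\mathbf C^n\setminus0:\zeta\cdot\zeta=0\}$ and $\mathcal N_-=\{\zeta\in\mathcal N:|\operatorname{Re}\zeta'|<-\operatorname{Re}\zeta_1\}$. In the presence of a bump, exponential solutions cannot depend holomorphically on $\zeta$, even if a small exponential loss is allowed.

**Lemma 3.1.** *There are $\delta,\varepsilon,c>0$, depending only on $n$, such that the following holds. Let $b$ be $\varepsilon$-flat and let $V$ be a $\delta$-bump. Let $v(\zeta,\cdot)$ be solutions of $(-\Delta+b+V)v=0$ in $\mathbb B_1$, holomorphic in $\zeta\in\mathcal N_-$, with*
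$$|v(\zeta,y)|\lesssim e^{\operatorname{Re}\zeta\cdot y+\varepsilon|\zeta|}.$$
*Then $|v(\zeta,y)|\lesssim e^{-c|\xi|}$ for $\zeta=(-|\xi|,i\xi)$, $\xi\in\mathbf R^{n-1}\setminus0$, and $|y|\le\delta/4$.*

*Proof.* By rotation about $e_1$ and compactness, it suffices to consider $\zeta/\tau$ in a fixed neighbourhood of $\zeta^0=-e_1+ie_2$, with $\tau$ large. We take $\varepsilon\le\delta/2$.

For a harmonic function $h$, let $Jh$ be the solution of $(-\Delta+b)u=0$ with the same Cauchy data on $\{y_3=0\}$. For $\omega\in\mathcal N$, put $E_\omega=J(e^{\omega\cdot y})$. Flatness, applied to finitely many thin cylinders, gives on $\mathbb B_1$
$$|E_\omega|+|\nabla E_\omega|\lesssim\exp\Big(\sum_{j\ne3}y_j\operatorname{Re}\omega_j+|y_3\operatorname{Re}\omega_3|+C\varepsilon|\omega|\Big).$$
Let $r=1/(4\sqrt n)$ and $\delta<r$. Let $\chi\in C_c^\infty(\mathbb B_1)$ equal $1$ on the cube $[-3r,3r]^n$. By Green's formula,
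$$t(\zeta,\omega):=\int VvE_\omega\,dy=\int v\,[\Delta,\chi]E_\omega\,dy.\tag{3.1}$$
This function is holomorphic, and $|t|\lesssim e^{C\delta\tau}$ for $|\zeta|,|\omega|\le3\tau$.

*Step 1: $t$ is small on a totally real set.* Put $\omega^0=e_1+ie_2$. Since $\zeta^0\cdot\omega^0\ne0$, the functions
$$k=\zeta+\omega,\qquad \omega''=(\omega_3,\dots,\omega_n)$$
are holomorphic coordinates on $\mathcal N\times\mathcal N$ near $(\zeta^0,\omega^0)$. By homogeneity, they can be used in a polydisc of radius $3\kappa\tau$ about $(2i\tau e_2,0)$, where $\kappa=\kappa(n)<r/2$.

Fix a purely imaginary $\omega''$. Both integrands in (3.1) then have the form $e^{k\cdot y}j(y,k)$, with $j$ holomorphic in $k$ and $|j|\lesssim e^{C\varepsilon\tau}$.

If $j$ is holomorphic and bounded by $1$ in the disc $|z|<2\kappa\tau$, and $s$ is real, then
$$\int_{-\kappa\tau}^{\kappa\tau}\frac{\sin 2rz}{\pi z}\,e^{-z^2/\tau}e^{isz}j(z)\,dz=\begin{cases}j(0)+O(e^{-c\tau}),&|s|\le r,\\ O(e^{-c\tau}),&|s|\ge3r.\end{cases}\tag{3.2}$$
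To see this, indent the contour at $0$ and split the sine into two exponentials. Move each contour to the other three sides of a rectangle of height $\kappa\tau$, in the half-plane where $e^{i(s\pm2r)z}$ decays. The integrands are $O(e^{-c\tau})$ there. The residues at $0$ cancel unless the two contours move in opposite directions. For all real $s$, the integral is $O(\tau)$.

Let $k$ be purely imaginary and within $\kappa\tau$ of $2i\tau e_2$. Integrate $t(k+iz,\omega'')$ over $z\in[-\kappa\tau,\kappa\tau]^n$ against $\prod_l e^{-z_l^2/\tau}\sin(2rz_l)/(\pi z_l)$. On $\operatorname{supp}V$ all $|y_l|\le r$, so the first expression in (3.1) gives $t(k,\omega'')+O(e^{-c\tau+C\varepsilon\tau})$. On $\operatorname{supp}\nabla\chi$ some $|y_l|\ge3r$, so the second gives $O(e^{-c\tau+C\varepsilon\tau})$. For small $\varepsilon$, we conclude that $|t|\lesssim e^{-c\tau}$ at these purely imaginary points $(k,\omega'')$.

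*Step 2: $t$ is small for all directions of $\omega$.* After division by $\tau$, the points just found form a fixed open piece of $i\mathbf R^{2n-2}$, which is not pluripolar. The manifold $\mathcal N\cap\{1/2<|\omega|<3\}$ is connected because $n\ge3$. By the two constants theorem [Kl], there is $\theta=\theta(n)>0$ such that $|t|\lesssim e^{-\theta c\tau+C\delta\tau}$ when $\zeta/\tau$ is near $\zeta^0$ and $|\omega|=\tau$. For small $\delta$ this gives
$$|t(\zeta,\omega)|\lesssim e^{-c_1\tau},\qquad |\omega|=\tau,\tag{3.3}$$
with $c_1\in(0,1)$ independent of $\delta$.

*Step 3: positivity.* Put $\mathcal F(h)=\int Vv\,Jh\,dy$. By flatness,
$$|\mathcal F(h)|\lesssim e^{C\delta\tau}\sup_{\mathbb B_{2\delta}}|h|.\tag{3.4}$$
Cauchy's formula and (3.3) give $|\mathcal F((\omega\cdot y)^l)|\lesssim e^{-c_1\tau}$ for $\omega\in\mathcal N$, $|\omega|=1$ and $l\le\tau$. The homogeneous harmonic polynomials of degree $l$ form an irreducible $SO(n)$-module of dimension $O(l^{n-2})$. Also $\|(\omega\cdot y)^l\|_{L^2(\mathbf S^{n-1})}\ge C^{-l-1}$. Schur orthogonality therefore gives, for such polynomials $h_l$ with $l\le\tau$,
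$$|\mathcal F(h_l)|\lesssim C_1^le^{-c_1\tau}\|h_l\|_{L^2(\mathbf S^{n-1})}.\tag{3.5}$$

Let $h=\sum h_l$ be harmonic and bounded by $1$ in $\mathbb B_{8\delta}$, so that $\|h_l\|_{L^2(\mathbf S^{n-1})}\lesssim(8\delta)^{-l}$. Use (3.5) for $l\le l_0=c_1\tau/(2\log(C_1/\delta))$, and (3.4) for $l>l_0$. We get
$$|\mathcal F(h)|\lesssim e^{-c_1\tau/2}+e^{C\delta\tau}2^{-l_0}.\tag{3.6}$$

Let $G$ be the Dirichlet inverse of $-\Delta+b$ in $\mathbb B_1$. It is a positive operator, since $|b|\le1$. The function $v^0=v+G(Vv)$ solves $(-\Delta+b)v^0=0$, and $|v^0|\lesssim e^{C\delta\tau}$ on $\mathbb B_{13\delta}$. By flatness, $\overline{v^0}=Jh$ on $\mathbb B_\delta$, where $h$ is harmonic in $\mathbb B_{8\delta}$ and $|h|\lesssim e^{C\delta\tau}$. Hence
$$\int V|v|^2\le\operatorname{Re}\int Vv\,\overline{v^0}=\operatorname{Re}\mathcal F(h)\lesssim e^{C\delta\tau}\big(e^{-c_1\tau/2}+2^{-l_0}\big).$$
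Since $\delta\log(1/\delta)\to0$, we can fix $\delta$ so that the right-hand side decays exponentially. Interior elliptic estimates finish the proof. ∎

### 3.2. Removing the end of a half-line

From now on $\delta$ is the constant of Lemma 3.1. Put
$$\Sigma_\varepsilon=\{(x,y):|x'-y'|\le\varepsilon,\ x_1-y_1\ge-\varepsilon\}.$$
A solution $W$ defined off $\Sigma_\varepsilon$ *extends* to an open set if some solution in that set agrees with $W$ off $\Sigma_\varepsilon$.

**Proposition 3.2.** *There are $c_0,\varepsilon_0\in(0,1)$, depending only on $n$, such that the following holds for $\varepsilon\le\varepsilon_0$. Let $b_1,b_2$ be $\varepsilon$-flat and let $V$ be a $\delta$-bump. If $W$ solves $(-\Delta+b_1,\,-\Delta+b_2+V)$ in $(\mathbb B_{21}\times\mathbb B_2)\setminus\Sigma_\varepsilon$, then $W$ extends to $\mathbb B_{c_0}\times\mathbb B_{c_0}$.*

*Proof.* Let $W^\flat(\cdot,y)$ be the harmonic function with the same Cauchy data on $\{x_1=-3\}$ as $W(\cdot,y)$. Apply flatness to cylinders parallel to $e_1$ whose $\varepsilon$-neighbourhoods avoid $\Sigma_\varepsilon$. This shows that $W^\flat$ solves $(-\Delta,-\Delta+b_2+V)$ in
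$$\big(\{-4<x_1<11,\ |x'|<4\}\times\mathbb B_{3/2}\big)\setminus\Sigma_{3\varepsilon}.$$

Let $\chi(x)$ vanish near $\{|x'|\le2,\ x_1\ge-2\}$ and equal $1$ outside $\{|x'|<3,\ x_1>-3\}$. Let $\vartheta(x_1)$ equal $1$ for $x_1\le9$ and $0$ for $x_1\ge10$. For $|y|\le1$, put
$$\mu(x,y)=\vartheta\,\Delta_x(\chi W^\flat),\qquad v(\zeta,y)=\int\mu(x,y)e^{\zeta\cdot x}\,dx .$$
Then $v$ is holomorphic in $\zeta$ and solves the equation in $y$.

To estimate $v$ at a given $y$, replace $\chi$ by a cutoff which vanishes near the fibre of $\Sigma_{3\varepsilon}$ and equals $1$ off the fibre of $\Sigma_{4\varepsilon}$. Since $e^{\zeta\cdot x}$ is harmonic, this changes $v$ only by an integral over $\{9\le x_1\le10,\ |x'|\le3\}$. For $\zeta\in\mathcal N_-$, we have there $\operatorname{Re}\zeta\cdot x\le6\operatorname{Re}\zeta_1\le\operatorname{Re}\zeta\cdot y$. Hence $|v(\zeta,y)|\lesssim e^{\operatorname{Re}\zeta\cdot y+C\varepsilon|\zeta|}$, and Lemma 3.1 applies if $\varepsilon_0$ is small.

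Let $\Gamma$ be the Newtonian fundamental solution of $\Delta$. The function $\chi W^\flat-\Gamma*_x\mu$ is harmonic for $x_1<9$. For $x_1<-3$ we have $\chi=1$, and
$$\Gamma*_x\mu=-\frac1{2(2\pi)^{n-1}}\int_{\mathbf R^{n-1}}e^{|\xi|x_1-i\xi\cdot x'}\,v\big((-|\xi|,i\xi),y\big)\frac{d\xi}{|\xi|}.$$
By Lemma 3.1, this integral converges for $x_1<c$ and $|y|<\delta/4$. So $W^\flat$ continues to that region.

Fix $c_0<\min(c/2,\delta/4)$ and require $\varepsilon_0<c_0$. Flatness in the converse direction, on the cylinder $\{|x_1+3|<3+c_0,\ |x'|<1\}$, gives a solution of the original pair. It has the Cauchy data of $W$ on $\{x_1=-3\}$, so it extends $W$. ∎

### 3.3. Propagation of the gain

**Lemma 3.3.** *Given $L_0\ge1$, there are $c',\varepsilon'>0$, depending only on $n$ and $L_0$, such that the following holds for $\varepsilon\le\varepsilon'$. Let $|x^0|\le L_0$, $x^0_1\ge1$, and $L=L_0+5$. If $W$ solves a pair in $(\mathbb B_L\times\mathbb B_L)\setminus\Sigma_\varepsilon$ and extends to $\mathbb B(x^0,c_0)^2$, then it extends to $\mathbb B_{c'}\times\mathbb B_{c'}$.*

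*Proof.* Let $\omega=x^0/|x^0|$, so that $\omega_1\ge1/L_0$. Put
$$f(y)=s(1+\omega\cdot y)-|y-(\omega\cdot y)\omega|^2,\qquad O_1=\mathbb B_L,\qquad O_2=\{f>0,\ \omega\cdot y<|x^0|\}.$$
Choose $s>0$ so small that the flat face of $O_2$ lies in $\mathbb B(x^0,c_0/4)$. Let $g=e^{\lambda f}-1$. Since $\omega\cdot\nabla f=s$, for large $\lambda$ the Hessian of $g$ has positive trace on all planes containing $\omega$.

Choose $\kappa>0$ so small that $\psi_2=\omega\cdot y+\kappa g$ is a Carleman weight and $\kappa g\le\omega_1c_0/2$ on $O_2$. Put $m=\kappa g(0)/4$ and $\psi_1=-\omega\cdot x+m|x|^2/(2L^2)$. Then $\psi_1$ is a Carleman weight, and $\Phi=\psi_1+\psi_2$ satisfies $\Phi(0,0)=4m$. On $\Sigma_\varepsilon$,
$$\Phi\le2\varepsilon+\tfrac m2+\kappa g(y)-\omega_1\max(x_1-y_1,0).$$
Let $S=\Sigma_\varepsilon\setminus\mathbb B(x^0,c_0)^2$. At a point of $S\cap\partial(O_1\times O_2)$, either $g(y)=0$ or $x_1-y_1\ge c_0/2$. So $\Phi\le m$ there if $\varepsilon$ is small.

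Lemma 2.1, applied to $\Phi-2m$, gives a solution in $\{\Phi>2m\}$. This set contains $\mathbb B_{c'}\times\mathbb B_{c'}$, and the solution equals $W$ where $\Phi>1$. The path $(-t\omega,0)$, $c'/2\le t\le2$, lies in $\{\Phi>2m\}\setminus\Sigma_\varepsilon$ and ends in $\{\Phi>1\}$. By unique continuation, the solution equals $W$ on the connected set $(\mathbb B_{c'}\times\mathbb B_{c'})\setminus\Sigma_\varepsilon$. ∎

## 4. Singularities close to the diagonal

Let $q_1,q_2$ be admissible, with $q_1$ smooth. Define $K_2$ as in Section 2.2, with the indices exchanged, so that it solves $(P_2,P_1)$.

Let $\mathcal U$ be the largest open set on which $u_1^\varphi=u_2^\varphi$ for all $\varphi$. On $\mathcal U$ we have $(q_1-q_2)u_1^\varphi=0$, hence $q_1=q_2$. For $x\in\mathcal U$ we have $K_1=G_2$ and $K_2=G_1$ off the diagonal.

Let $r(x)$ be the infimum of the $r$ such that $K_2$ exists on $X\times(\Omega\setminus\overline{\mathbb B}(x,r))$ for some neighbourhood $X$ of $x$. This function is upper semicontinuous and vanishes on $\mathcal U$.

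**Proposition 4.1.** *There is $\varepsilon_1=\varepsilon_1(n)>0$ with the following property. If $\mathbb B(a,2s)\subset\Omega$, $\mathbb B(a,s/3)\subset\mathcal U$, and $r\le\varepsilon_1s$ on $\overline{\mathbb B}(a,s)$, then $\mathbb B(a,3s/4)\subset\mathcal U$.*

We normalize $a=0$ and $s=1$.

### 4.1. Shrinking the singular set

**Lemma 4.2.** *Under these hypotheses, $r=0$ on $\mathbb B_{3/4}$.*

*Proof.* We first prove the following claim. Let $\rho(x)=Ae^{-N/|x|}$ with $A>0$ and $N\ge3$, and let $1/4\le|x^0|\le1$. If $r\le\rho$ near $x^0$ and $\rho(x^0)\le c_nN^{-2}$, then $r(x^0)<\rho(x^0)$.

Put $d=\nabla\log\rho(x^0)$ and $z=x^0-2d/|d|^2$. Then $\log(\rho/|x-z|^2)$ is critical at $x^0$. Consider a 2-plane making an angle $\alpha$ with $x^0$. The trace on this plane of the Hessian at $x^0$ is
$$\frac N{|x^0|^3}(3\sin^2\alpha-1)-\frac{N^2}{|x^0|^4}\sin^2\alpha\le-\frac N{|x^0|^3}.$$
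Move the origin to $z$, and dilate so that $|x^0|=1$, rescaling $\rho$ as a length. These traces are now at most $-1/N$. The new value $\sigma=\rho(x^0)$ is at most $8c_n/N$, and the first two derivatives of $\rho$ at $x^0$ are $O(\sigma)$.

For a unit vector $\omega$, let $\psi(y)=\omega\cdot y/|y|^2$. Inversion maps balls to balls, so
$$\psi^*(x):=\max_{|y-x|\le\rho(x)}\psi(y)=\frac{\omega\cdot x+\rho}{|x|^2-\rho^2}=\psi(x)+\frac{\rho}{|x|^2}+O(\sigma^2),$$
where the error is measured in the 2-jet at $x^0$. Every point $y^0$ of the sphere $|y-x^0|=\sigma$ is the maximizer for some $\omega$.

In the inverted coordinates $x/|x|^2$, the function $\psi$ is linear. The Hessian of $\psi^*$ at $x^0$ therefore has trace at most $-\sigma/N+C\sigma^2$ on every 2-plane, and this is negative for small $c_n$. Thus $-\psi^*$ is a Carleman weight near $x^0$. If $h$ is increasing and slightly convex, and $\kappa>0$ is small, then
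$$\psi_1=-h\circ\psi^*-\kappa|x-x^0|^2,\qquad\psi_2=h\circ\psi-\kappa|y-y^0|^2$$
are Carleman weights near $x^0$ and $y^0$. On $\{|y-x|\le\rho(x)\}$, their sum has a strict maximum, equal to $0$, at $(x^0,y^0)$.

Lemma 2.1, with a small positive constant added to $\Phi$, extends $K_2$ to a neighbourhood of $(x^0,y^0)$. By unique continuation, these extensions agree with $K_2$ where $|y-x|>\rho(x)$, and they patch together along the sphere. This proves the claim.

Return to the original coordinates. Put $\varepsilon_k=2^{1-k}\varepsilon_1$, $N_k=(c_n/\varepsilon_k)^{1/2}$, $R_1=1$ and $R_{k+1}=R_k-1/N_k$. For small $\varepsilon_1$, all $R_k$ exceed $3/4$. Suppose that $r\le\varepsilon_k$ on $\overline{\mathbb B}_{R_k}$, and let $\rho=\varepsilon_k\exp(N_k/R_k-N_k/|x|)$.

If the maximum of $r/\rho$ on $\{1/4\le|x|\le R_k\}$ exceeded $1$, it would be attained at an interior point. A multiple of $\rho$ would then contradict the claim. Hence $r\le\rho$ on this annulus, and $r\le\varepsilon_{k+1}$ on $\overline{\mathbb B}_{R_{k+1}}$. The lemma follows by induction. ∎

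### 4.2. An estimate on shrinking spheres

Let $\mathcal H$ be the space of real harmonic functions $h=\sum h_m$ of $z\in\mathbb B_1$, where $h_m$ is homogeneous of degree $m$, with the norm
$$|h|^2=\sum_m(2m+n-2)\|h_m\|^2_{L^2(\mathbf S^{n-1})}.$$
This norm is equivalent to that of $H^1(\mathbb B_1)$. In degree $m$, write $\ell=m+(n-2)/2$ and $s=m+1$. Put
$$D_j=\partial_{z_j},\qquad Z_j=2\ell z_j-|z|^2\partial_{z_j},\qquad L_{jk}=z_j\partial_{z_k}-z_k\partial_{z_j}.$$
These operators are $O(s)$ in degree $m$. Direct computation gives $Z_j=D_j^*$, $L_{jk}^*=-L_{jk}$, $\sum Z_j^2=0$, and
$$[D_k,Z_j]=2\ell\delta_{jk}+2L_{jk},\qquad\sum_j|L_{j1}h_m|^2=m|h_m|^2+|D_1h_m|^2\le m(m+n-2)|h_m|^2.\tag{4.1}$$

Fix small $\varepsilon,d>0$. For $0<t\le\varepsilon d$, let $\rho=\rho(x_1)$ solve $\rho'=\varepsilon\rho/(\rho+t)$ with $\rho(d)=t$, and put $\beta=\rho'/\rho$. Then
$$\rho\beta\le\varepsilon,\qquad-\beta'=\rho\beta^3/\varepsilon\le\beta^2,\qquad|\beta''|\le4\beta^3 .\tag{4.2}$$
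For $x_1\le3d$ we have $\rho\le d$ and $\beta\ge1$. For $x_1\le d$ we have $\rho\le t$. As $t\to0$, $\rho$ converges smoothly to $\varepsilon(x_1-d)$ on $[2d,3d]$.

On $\mathcal H$-valued functions of $x$, define in degree $m$
$$\nabla_j=\partial_{x_j}+s\beta\delta_{j1},\qquad\nabla_j^*=-\partial_{x_j}+s\beta\delta_{j1}.$$
Then put
$$A=\rho\sum\nabla_j^2,\qquad X=\sum Z_j\nabla_j,\qquad\mathcal P=A+2X,$$
$$N(v)=\sum_m\int s\rho\beta\,\big(|\partial_xv_m|^2+s^2\beta^2|v_m|^2\big)\,dx .$$

**Lemma 4.3.** *If $\varepsilon=\varepsilon(n)$ is small enough, then $\|\beta v\|^2+N(v)\le C_n\|\mathcal Pv\|^2$ for all compactly supported $v$ which are $H^2$ in $x$ and smooth on the sphere.*

*Proof.* Put $Y=\sum D_j\nabla_j^*$ and $A^\sharp=\rho\sum(\nabla_j^*)^2$. First let $v$ have degree $m$. Use (4.1), the relation $[\nabla_k^*,\nabla_j]=-2s\beta'\delta_{j1}\delta_{k1}$, and integration by parts. This gives
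$$\|Xv\|^2-\|Yv\|^2=\int\Big(2\ell\sum_j|\nabla_jv|^2-4s\beta\sum_j\langle\partial_{x_j}v,L_{j1}v\rangle+2s|\beta'||D_1v|^2\Big)dx .$$
Put $\kappa=s/\ell$ and $\Theta=\ell^2|v|^2-\sum_j|L_{j1}v|^2$. Completing the square, the right-hand side becomes
$$2\ell\int\Big(\sum_j|\partial_{x_j}v-\kappa\beta L_{j1}v|^2+\kappa^2\beta^2\Theta+|\beta'|\big(s|v|^2+\kappa|D_1v|^2\big)\Big)dx .$$
By (4.1), $\Theta\ge|v|^2/4$ and $\Theta+|D_1v|^2=(\ell^2-m)|v|^2\ge cs^2|v|^2$. Since $|\beta'|\le\beta^2$, the integrand controls $\beta^2|v|^2+s^2|\beta'||v|^2$. Using (4.2) and summing over $m$, we obtain for general $v$
$$\|Xv\|^2-\|Yv\|^2\ge c\big(\|\beta v\|^2+\varepsilon^{-1}N(v)\big).\tag{4.3}$$

The remaining terms are $O(N(v))$. Indeed,
$$\|Av_m\|^2-\|A^\sharp v_m\|^2=4\int\rho^2s\,\big\langle(\Delta+s^2\beta^2)v_m,(2\beta\partial_{x_1}+\beta')v_m\big\rangle\,dx.$$
After integration by parts, (4.2) shows that the sum of these terms is $O(N(v))$.

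Next, write $\nabla^+$ for $\nabla$ with $s+1$ in place of $s$. Then
$$(Av,Xv)-(A^\sharp v,Yv)=\sum_{m,j}(T_{j}D_jv_{m+1},v_m),\qquad T_j=\sum_k\big(\nabla_j^*\rho\,(\nabla_k^+)^2-\nabla_k^2\,\rho\,\nabla_j^{+*}\big).$$
The terms of total order three in $\partial_x$ and $s\beta$ cancel. Thus $T_j=\sum_{|\alpha|\le2}c_\alpha\partial_x^\alpha$ with $|c_\alpha|\le C\rho\beta(s\beta)^{2-|\alpha|}$, and with $|c_\alpha'|\le C\rho\beta^2$ for $|\alpha|=2$. Since $D_j=O(s)$, one integration by parts bounds the sum by $CN(v)$.

Altogether,
$$\|\mathcal Pv\|^2=\|(A^\sharp+2Y)v\|^2+4\big(\|Xv\|^2-\|Yv\|^2\big)+O(N(v)).$$
For small $\varepsilon$, the lemma follows from (4.3). ∎

### 4.3. End of the proof of Proposition 4.1

Suppose that the conclusion fails. The largest ball centred at $0$ and contained in $\mathcal U$ then has a boundary point $p\in\mathbb B_{3/4}\setminus\mathcal U$. Apply the Kelvin transform with centre $0$, followed by a similarity. We may then assume that $p=0$ and that, near $0$, the complement of $\mathcal U$ lies in $\{x_1\ge|x'|^2\}$. Near $0$, the new $q_1$ is smooth and the new $q_2$ is bounded. By Lemma 4.2, $K_2$ is a solution off the diagonal there.

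Put $w_x(z)=u_1^\varphi(x+\rho(x_1)z)$, and let $h(x)\in\mathcal H$ have the same boundary values as $w_x$. Green's formula expresses $u_2^\varphi(x)$ in terms of the Cauchy data of $K_2(x,\cdot)$ and $u_1^\varphi$ on the sphere $|y-x|=\rho$. Solving the Dirichlet problem for $P_1$ in this small ball, we obtain
$$u_2^\varphi(x)-u_1^\varphi(x)=\langle\rho v(x),h(x)\rangle .\tag{4.4}$$
Here $v$ is independent of $\varphi$, smooth on the sphere, and $H^2$ in $x$. By Runge approximation, the functions $h(x)$ are dense in $\mathcal H$ as $\varphi$ runs over a countable dense set. In particular, $v=0$ on $\mathcal U$.

We now derive an equation for $v$. We have $\partial_{x_j}w_x=a_jw_x$, where $a_j=\rho^{-1}\partial_{z_j}+\beta\delta_{j1}z\cdot\partial_z$. The operators $a_j$ preserve harmonic functions. Elliptic regularity gives $\|w_x-h\|_{H^3(\mathbb B_1)}\le C\rho^2|h|$. Taking traces on the sphere and using (4.2), we find
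$$\partial_{x_j}h=a_jh+R_jh,\qquad\Delta_xh=\sum_j\big((\partial_{x_j}a_j)+a_j^2\big)h+R_0h,$$
where $\|R_j\|\le C\rho$ for $j\ge1$, and $\|R_0\|\le C$, as operators on $\mathcal H$.

The operators $\partial_{x_j}+\beta\delta_{j1}z\cdot\partial_z$ commute with $\rho^{-1}Z_k$, and $\sum Z_j^2=0$. Therefore $\sum_j(\partial_{x_j}+a_j^*)^2(\rho v)=\mathcal Pv$. Apply $\Delta_x$ to (4.4), and use
$$\Delta(u_2^\varphi-u_1^\varphi)=q_2(u_2^\varphi-u_1^\varphi)+(q_2-q_1)u_1^\varphi,\qquad|u_1^\varphi(x)|\le C|h(x)|.$$
By density of the $h(x)$,
$$|\mathcal Pv|\le C\big(\rho^2|\partial_xv|+\rho|v|+1\big),$$
with $C$ independent of $t$ and of small $d$.

Let $\chi(x_1)$ equal $1$ for $x_1\le2d$ and $0$ for $x_1\ge3d$. Then $\chi v$ has compact support. On $\{2d\le x_1\le3d\}$ the radii converge smoothly to a positive limit, so the terms containing derivatives of $\chi$ stay bounded as $t\to0$. Apply Lemma 4.3 to $\chi v$. For small $d$, the terms $\rho^2|\partial_x(\chi v)|$ and $\rho|\chi v|$ are absorbed. Hence $\|\chi v\|$ is bounded independently of $t$.

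For $x_1<d$ we have $\rho\le t$, and $|h(x)|$ is bounded. Letting $t\to0$ in (4.4) gives $u_1^\varphi=u_2^\varphi$ near $p$ for all $\varphi$. This contradicts $p\notin\mathcal U$. ∎

## 5. Application to data on disjoint sets

### 5.1. Lattices of bumps

Choose a lattice $\mathcal L\subset\mathbf R^n$ whose only linear isometries are $\pm\mathrm{Id}$. No affine reflection maps $\mathcal L$ into itself. The pairs consisting of a point modulo $\mathcal L$ and a hyperplane through it form a compact set. After dilating $\mathcal L$, we therefore have the following properties, for some $L_0=L_0(n)$.

* Distinct points of $\mathcal L$ are at distance at least $100$.
* For every point $p$ and every hyperplane through $p$, there is $z\in\mathcal L$ with $|z-p|\le L_0$ whose mirror image is at distance at least $100$ from $\mathcal L$.

Fix a radial $\delta$-bump $V\le1$. For a real polynomial $q_0$, consider the potentials
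$$q_1(x)=q_0(x)+t\sum_{z\in\mathcal L}V(x/\eta-z),\qquad0<t\le1.\tag{5.1}$$

**Proposition 5.1.** *Given $q_0$, $B$ and $M,R>0$, there is $\eta>0$ with the following property. Let $q_1$ be admissible and of the form (5.1), and let $q_2$ be admissible with $|q_2|\le M$. If $U=\mathbb B(a,R)\subset\mathcal U$ and $\mathbb B(a,4R)\subset\Omega$, then $\mathbb B(a,R+c\eta)\subset\mathcal U$, where $c=c(n)>0$.*

*Proof.* Let $c',\varepsilon',L$ be given by Lemma 3.3, and fix $\varepsilon\le\min(\varepsilon_0,\varepsilon',c'\varepsilon_1/16,c'/100)$. Let $p\in\partial U$, and use the coordinates of Proposition 2.2. We choose $\eta$, independently of $p$, $t$ and $q_2$, so small that:

* Proposition 2.2 applies to $K_1$ and $K_2$, with parameters $L+25$ and $\varepsilon/3$;
* Corollary 2.3 applies with parameter $\varepsilon$;
* $U$ contains $\mathbb B_{L+25}\cap\{x_1<-\varepsilon/3\}$.

The function
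$$W(x,y)=K_1(x,y)-K_2(y,x)$$
solves $(P_1,P_2)$. On $U\times U$ it equals $G_2-G_1$, which is a solution across the diagonal because $q_1=q_2$ in $U$. By the definition of $I_x$, the function $W(x,y^*)$ is therefore a solution in $(\mathbb B_{L+25}\times\mathbb B_{L+25})\setminus\Sigma_\varepsilon$.

By the choice of $\mathcal L$, there is $x^0$ with $|x^0|\le L_0$ and $x_1^0\ge50$ such that one of the points $x^0,(x^0)^*$ is the cent of a bump, while the other is at distance at least $100$ from all such centres. In $\mathbb B((x^0)^*,25)\subset U$ we have $P_2=P_1$. So near $(x^0,x^0)$, the function $W(x,y^*)$ solves a pair of equations with $\varepsilon$-flat potentials, exactly one of which is perturbed by a bump.

If the bump is in the second variable, Proposition 3.2 applies after a translation. Otherwise we also use the map $(x,y)\mapsto(y^*,x^*)$, which preserves $\Sigma_\varepsilon$. In both cases $W(x,y^*)$ extends to $\mathbb B(x^0,c_0)^2$. By Lemma 3.3, there is a solution $\widetilde W$ in $\mathbb B_{c'}\times\mathbb B_{c'}$ which equals $W$ when $|x'-y'|>\varepsilon$.

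In this product of balls, $K_2(y,x)$ is defined on
$$\{|x'-y'|>\varepsilon\}\cup\{x_1>y_1+\varepsilon\},$$
and $K_1(x,y)-\widetilde W(x,y)$ is defined on
$$\{|x'-y'|>\varepsilon\}\cup\{y_1>x_1+\varepsilon\}.$$
The two functions agree on the intersection of these sets. Together they define a solution for $|x-y|>2\varepsilon$. When $|y|<c'/4$, it agrees with $K_2(y,x)$ on the shell $c'/2<|x|<c'$, by unique continuation. Hence $r\le2\varepsilon$ on $\mathbb B_{c'/4}$.

Proposition 4.1, with centre $-c'e_1/16$ and $s=c'/8$, gives $\mathbb B_{c'/32}\subset\mathcal U$. Since $p\in\partial U$ was arbitrary, the result follows with $c=c'/32$. ∎

### 5.2. End of the proof of Theorem 1.3

The admissible potentials form an open dense subset $\mathcal O$ of the Fréchet space $C^\infty(\overline\Omega)$. Let $B$ run over a countable base of $\partial\Omega$, and $U_0$ over a countable base of balls in $\Omega$. Let $g$ run over a countable subset of $C_c^\infty(\Omega)$ which is dense in $L^1$, and let $M\in\mathbf N$. Define $\mathcal E=\mathcal E(B,U_0,g,M)$ as the set of $q_1\in\mathcal O$ for which some admissible $q_2$ satisfies
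$$\|q_2\|_{L^\infty}\le M,\qquad\|G_2\|_{L^2\to L^2}\le M,\qquad U_0\subset\mathcal U,\qquad\Big|\int(q_1-q_2)g\,dx\Big|\ge\frac1M .$$

*The set $\mathcal E$ is closed in $\mathcal O$.* Let $q_1^k\to q_1$ in $\mathcal O$. Pass to a subsequence along which the corresponding $q_2^k$ converge weak-$*$ to some $q_2$. By Rellich's theorem and the bound on the Green operators, $q_2$ is admissible with $\|G_2\|\le M$, and the solutions converge in $L^2$. All four conditions pass to the limit.

*The set $\mathcal E$ has empty interior.* Polynomials are dense in $C^\infty(\overline\Omega)$, so it suffices to approximate an admissible polynomial $q_0$ by potentials outside $\mathcal E$. Choose $R$ so small that the centre of $U_0$ can be joined to every point of $\operatorname{supp}g$ by a path at distance more than $4R$ from $\partial\Omega$. Take $R$ also smaller than the radius of $U_0$, and let $\eta$ be given by Proposition 5.1.

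As $t\to0$, the potentials (5.1) tend to $q_0$ in $C^\infty(\overline\Omega)$, so they are admissible for small $t$. Suppose that $|q_2|\le M$ and $U_0\subset\mathcal U$. Proposition 5.1 lets us slide a ball of radius $R$ along the chosen paths without leaving $\mathcal U$. Thus $q_1=q_2$ on $\operatorname{supp}g$, and $q_1\notin\mathcal E$.

By Baire's theorem, $\mathcal G=\mathcal O\setminus\bigcup\mathcal E$ is a dense $G_\delta$ set.

Now let $q_1\in\mathcal G$ and $q_2$ satisfy the hypotheses of the theorem. The maps $\Lambda_{q_j}$ are symmetric, so we may exchange $B$ and $F$ and assume that $q_1=q_2$ near a point of $F$. We may also shrink $B$ to an element of the base. Near that point, $u_1^\varphi-u_2^\varphi$ solves $P_1u=0$ and has zero Cauchy data on $F$. By unique continuation, $\mathcal U$ contains some $U_0$. If $q_1\ne q_2$, then $q_1\in\mathcal E(B,U_0,g,M)$ for suitable $g$ and $M$, a contradiction. ∎

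### 5.3. End of the proof of Theorem 1.4

Let $B$ now be a ball with closure in $\Omega$. Put $H=L^2(B)$, $u_j^\varphi=G_j\varphi$ and $\Omega_1=\Omega\setminus\overline B$. Replace the second condition in (2.3) by $\int_B\varphi K_1\,dy=u_1^\varphi(x)$. Keep all other balls and convex sets, and the supports of the cutoffs, inside $\Omega_1$.

Runge approximation and (2.4) remain valid. In the proof of Proposition 2.2, $\mathcal A^*g$ is now $w|_B$, and the Hölder estimate in Step 1 is propagation of smallness from $B$ [ARRV]. The boundary was used nowhere else, so Proposition 5.1 holds in $\Omega_1$.

Define exceptional sets as in Section 5.2, with $B$ in a countable base of balls, $U_0\subset\Omega_1$ and $g\in C_c^\infty(\Omega_1)$. They are closed and have empty interior for the same reasons. We remove them from $\mathcal G$.

Suppose that $q_1\in\mathcal G$ and that the Green functions agree on $F\times B$. For every sufficiently small ball $B_0\subset B$ of the base, the solutions with source in $B_0$ agree on a ball contained in $F\setminus\overline{B_0}$. Hence $q_1=q_2$ in $\Omega\setminus\overline{B_0}$. Two such balls with disjoint closures give $q_1=q_2$ in $\Omega$. ∎
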